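\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\NI}{\noindent}
\newcommand{\QED}{\hfill$\Box$\medskip}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Calabi-Yau Manifolds and Minimizing Geodesics]{Calabi-Yau Manifolds and Locally Minimizing Closed Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{Key words: closed geodesics, Ricci-flat K\"ahler metrics, crepant resolutions.}
\thanks{2020 Mathematics Subject Classification: 53C22, 53C25, 53C26}

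\begin{abstract}
Gao and Douglas conjectured that a compact non-flat Calabi-Yau manifold of real dimension $D$ has closed geodesics which locally minimize length, and that about $L^D$ of them are shorter than $L$. I disprove both assertions. No Ricci-flat K3 surface has such a geodesic, and there are irreducible hyperk\"ahler counterexamples in every dimension divisible by four. There is also a threefold with holonomy $SU(3)$ on which these geodesics have bounded length. On the other hand, for every $n\geq3$, I construct simply connected manifolds with holonomy $SU(n)$ which have arbitrarily many of them. The examples are resolutions of quotients of products. In the last family, the geodesics lie near a multiple fibre of an elliptic fibration.
\end{abstract}

\maketitle

\section{Introduction}

By a Calabi-Yau manifold we mean a compact simply connected K\"ahler manifold with a Ricci-flat metric. Yau's theorem \cite{yau} provides such metrics in abundance, but says little about their geodesics. Every closed curve is contractible, so a closed geodesic cannot be found by minimizing length in a homotopy class. One may still ask for local minima of length. Guided by the winding states of the nonlinear sigma model, Gao and Douglas \cite{gd} conjectured that they exist on every compact non-flat Calabi-Yau manifold, with K3 surfaces and the quintic as the named examples. They also conjectured that the number of those shorter than $L$ grows like $L^D$, where $D$ is the real dimension.

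The earlier results concern the second variation on K3 surfaces. Bourguignon and Yau \cite{by} showed that the curvature vanishes along a stable closed geodesic; see also \cite{bou}. Such a geodesic is therefore degenerate, and the second variation cannot decide whether it is a local minimum. Lye \cite{lye} restricted the position of stable closed geodesics on Kummer surfaces near the orbifold limit, and showed that symmetry can force a closed geodesic to be stable. Oliveira \cite{ol} located closed geodesics on collapsing K3 surfaces and computed their indices. To my knowledge, the existence of a local minimum has been neither proved nor ruled out on any Calabi-Yau manifold. It turns out that the holonomy group matters.

\smallskip

\NI{\bf Main Theorem}
\begin{enumerate}
\item[(a)] No Ricci-flat K\"ahler metric on a K3 surface has a locally minimizing closed geodesic.
\item[(b)] For every $m\geq2$, there is a Calabi-Yau manifold with holonomy $Sp(m)$ which has no locally minimizing closed geodesic.
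\item[(c)] There is a Calabi-Yau threefold with holonomy $SU(3)$ on which the stable closed geodesics, and in particular the locally minimizing ones, have bounded length.
\item[(d)] For every $n\geq3$, there is a simply connected projective $n$-fold which, for each $N$, carries a K\"ahler metric with holonomy $SU(n)$ and at least $N$ geometrically distinct locally minimizing closed geodesics.
\end{enumerate}
The properties in (b), (c) and (d) persist under small deformations of the Ricci-flat K\"ahler structure.

\smallskip

Thus the existence assertion of the conjecture fails in every dimension $D=4m$. The counting assertion fails for $D=6$ even with full holonomy, however one counts iterates or continuous families.

The construction is taken from Shu's work \cite{shu} on constant scalar curvature K\"ahler metrics. To reach every deformation class of properly elliptic surfaces with positive Euler number, Shu starts from a product with an elliptic curve, creates multiple fibres, divides by an involution, and resolves the double points. The gluing theorem of Arezzo and Pacard \cite{ap} then carries the locally product metric over to the resolution. We apply the same operations to the product of an elliptic curve and a Calabi-Yau manifold. On a surface, multiple fibres contribute to the canonical divisor. In higher dimensions, a multiple fibre over an isolated point does not. The twisting around such a fibre traps closed geodesics, while the involution kills the fundamental group. This gives (d). Without the multiple fibres, the construction is that of Borcea and Voisin \cite{bor,voi}.

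In section 2, we show that a locally minimizing closed geodesic in a hyperk\"ahler manifold lies in a flat, totally geodesic copy of $\HH$. The proof turns the computation of Bourguignon and Yau into a degenerate elliptic inequality on a space of broken geodesics, to which Bony's maximum principle \cite{bony} applies. A similar passage from stability to local flatness was made for least area tori by Cai and Galloway \cite{cg}. Section 3 contains the construction for (d). In section 4, we prove (a), (b) and (c), treating one holonomy group at a time. For the last two, we again compare a resolution with the quotient of a product.

\section{Closed geodesics}

In this section, we fix the terminology and prove two general restrictions on closed geodesics, one for Ricci-flat K\"ahler manifolds and one for hyperk\"ahler manifolds. We use throughout that Ricci-flat metrics are real analytic \cite{dk}.

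\subsection{Stable and minimizing geodesics}\

Write $K(v,w)=\langle R(v,w)w,v\rangle$, and on a K\"ahler manifold put $H(v)=K(v,Jv)$. The index form of a geodesic $c$ is
$$Q_c(Y)=\int\big(|Y'|^2-K(Y,\dot c)\big)\,dt.$$

\begin{defn}
A nonconstant closed geodesic $\gamma$ is called locally minimizing, or simply minimizing, if no closed curve in some $C^0$-neighborhood of $\gamma$ is shorter. It is called stable if $Q_\gamma\geq0$ on periodic vector fields.
\end{defn}

A minimizing geodesic is stable. The next lemma is a Riemannian form of the focusing argument of Hawking and Penrose \cite{hp}.

\begin{lemma}\label{focus}
Let $X$ be a compact Ricci-flat K\"ahler manifold, and assume
\begin{equation}\tag{$*$}
\text{there is no unit speed geodesic $c:\R\to X$ with $H(\dot c)\equiv0$.}
\end{equation}
Then the stable closed geodesics of $X$ have bounded length. Moreover, $(*)$ is preserved by small smooth perturbations of the K\"ahler structure.
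\end{lemma}

\NI{\it Proof.} Suppose there are stable closed geodesics whose lengths tend to infinity. A subsequence converges on compact intervals to a geodesic $c:\R\to X$ with $Q_c\geq0$ on compactly supported fields. Let $e_1,\dots,e_D$ be a parallel orthonormal frame along $c$. Choose compactly supported functions $\chi_T$, equal to $1$ on $[-T,T]$, with $\int(\chi_T')^2\to0$. Since the Ricci tensor vanishes,
$$\sum_iQ_c(\chi_Te_i)=D\int(\chi_T')^2\longrightarrow0,$$
so each summand tends to zero. By the Cauchy-Schwarz inequality, $Q_c(\chi_Te_i,Y)\to0$ for every compactly supported $Y$. This says that $R(e_i,\dot c)\dot c=0$ for all $i$, contrary to $(*)$. The last statement follows from the compactness of the unit tangent bundle. \QED

\subsection{Broken geodesics}\label{broken}\

Let $\gamma$ be a minimizing closed geodesic of length $\ell$. Parametrize it by $\R/k\Z$, with $k$ so large that $\ell/k$ is much smaller than the injectivity radius near $\gamma$. Let $\mathcal U$ be a small neighborhood of $x^0=(\gamma(1),\dots,\gamma(k))$ in $X^k$. For $x\in\mathcal U$, let $c_i:[0,1]\to X$ be the short geodesic from $x_i$ to $x_{i+1}$, with indices modulo $k$, and set
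$$\mathcal E(x)=\frac12\sum_id(x_i,x_{i+1})^2,\qquad u_i=\dot c_i(0),\qquad w_i=u_i-\dot c_{i-1}(1).$$
The first variation formula gives $\nabla\mathcal E=-(w_1,\dots,w_k)$. The second variation formula and the index lemma give
\begin{equation}\label{index}
\Hess\mathcal E(V,V)\leq\sum_iQ_{c_i}(Y_i)
\end{equation}
whenever $Y_i$ is a field along $c_i$ with end values $V_i$ and $V_{i+1}$; see \cite{mi}.

\begin{lemma}\label{minset}
We have $\mathcal E\geq\mathcal E(x^0)$ on $\mathcal U$. If equality holds at $x$, then the segments $c_i$ form a minimizing closed geodesic of length $\ell$.
\end{lemma}

\NI{\it Proof.} The polygon with vertices $x_i$ is close to $\gamma$, so its length $\ell(x)$ is at least $\ell$. Hence $2k\mathcal E(x)\geq\ell(x)^2\geq\ell^2=2k\mathcal E(x^0)$. In the case of equality, $\nabla\mathcal E(x)=0$, so the polygon is a smooth closed geodesic of length $\ell$. It lies in an open set of curves none of which is shorter than $\ell$. \QED

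\subsection{Geodesics in hyperk\"ahler manifolds}\

Let $(X,g,I_1,I_2,I_3)$ be hyperk\"ahler. For $y\in\R^3$, put $I_y=\sum y_aI_a$.

\begin{lemma}\label{sum}
For every tangent vector $v$, we have $\sum_aK(v,I_av)=0$. Along a stable closed geodesic $\gamma$, we have $R(I_a\dot\gamma,\dot\gamma)\dot\gamma=0$ for $a=1,2,3$.
\end{lemma}

\NI{\it Proof.} (cf. \cite{by}) The Bianchi identity gives
$$\langle R(v,I_1v)I_1w,w\rangle=K(v,w)+K(v,I_1w).$$
Take $w=I_2v$. The curvature endomorphisms commute with $I_2$, so the left side is $-K(v,I_1v)$. This proves the first statement.

The fields $I_a\dot\gamma$ are parallel and periodic, so $\sum_aQ_\gamma(I_a\dot\gamma)=0$. If $\gamma$ is stable, each of them lies in the kernel of $Q_\gamma$ and is a Jacobi field. \QED

We need the following form of the strong maximum principle.

\begin{thm}(Bony \cite{bony}; see \cite{bs})\label{bony}
Let $f\geq0$ be a smooth function and $V_1,\dots,V_s$ be smooth vector fields on a Riemannian manifold. Assume that
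$$\sum_a\Hess f(V_a,V_a)\leq C|\nabla f|.$$
Then an integral curve of a linear combination of the $V_a$ which starts in $\{f=0\}$ stays in $\{f=0\}$.
\end{thm}

\begin{defn}
A flat quaternionic line in $X$ is a totally geodesic isometric immersion $\Phi:\HH\to X$ whose differential commutes with $I_1,I_2,I_3$. Here $\HH$ has its flat hyperk\"ahler structure.
\end{defn}

\begin{thm}\label{line}
In a complete hyperk\"ahler manifold, every minimizing closed geodesic is contained in the image of a flat quaternionic line.
\end{thm}

\NI{\it Proof.} We use the notation of section \ref{broken}. Define vector fields on $\mathcal U$ by $V_a(x)=(I_au_1,\dots,I_au_k)$. Let $W_i$ be the parallel field along $c_i$ with $W_i(1)=w_{i+1}$. The field $I_a(\dot c_i+tW_i)$ has end values $I_au_i$ and $I_au_{i+1}$, and its index form is $Q_{c_i}(I_a\dot c_i)+O(|w_{i+1}|)$. By \eqref{index} and Lemma \ref{sum},
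$$\sum_a\Hess\mathcal E(V_a,V_a)\leq C\sum_i|w_i|\leq C'|\nabla\mathcal E|.$$
Apply Theorem \ref{bony} to $\mathcal E-\mathcal E(x^0)$. For small $y\in\R^3$, the integral curve of $\sum y_aV_a$ through $x^0$ stays in the minimum set of $\mathcal E$ for $0\leq s\leq1$. By Lemma \ref{minset}, it defines a smooth family $c(s,\cdot)$ of minimizing closed geodesics with $c(0,\cdot)=\gamma$.

Both $\partial_sc$ and, by Lemma \ref{sum}, $I_y\partial_tc$ are Jacobi fields along $c(s,\cdot)$. They agree at integer times, which are not conjugate along the short segments. Hence $\partial_sc=I_y\partial_tc$, and
\begin{equation}\label{par}
\nabla_s\partial_tc=\nabla_t\partial_sc=I_y\nabla_t\partial_tc=0,\qquad
\nabla_s\partial_sc=I_y\nabla_s\partial_tc=0.
\end{equation}
Therefore $c(s,t)=\Psi(t,sy)$, where
$$\Psi(t,y)=\exp_{\gamma(t)}\big(I_y\dot\gamma(t)\big).$$

Put $u=\partial_t\Psi$. Each curve $\Psi(\cdot,y)$ is a minimizing closed geodesic, so $R(v,u)u=0$ for every $v$ in the quaternionic span of $u$. For a unit vector $\nu\in\R^3$, the K\"ahler symmetries of the curvature give
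$$R(I_au,I_\nu u)I_\nu u=I_\nu R(I_\nu^{-1}I_au,u)u=0.$$
The geodesic $s\mapsto\Psi(t,sy)$ has velocity $I_yu$, and $u$ is parallel along it by \eqref{par}. Thus $sI_au$ is a Jacobi field along this geodesic. It has the same initial conditions as the Jacobi field $s\,(\partial\Psi/\partial y_a)(t,sy)$, so
$$\frac{\partial\Psi}{\partial y_a}=I_au.$$
It follows that $\nabla_{y_a}u=\nabla_t(I_au)=0$. Hence $u$ and the $I_au$ are parallel along $\Psi$. Up to a constant scale, $\Psi$ is a totally geodesic isometric immersion of a flat domain, and its differential is quaternion-linear.

Let $v$ be the unit tangent of $\gamma$ at $\gamma(0)$. We have shown that $\Phi(q)=\exp_{\gamma(0)}(qv)$ satisfies the equations of a flat quaternionic line near $q=0$. The map $\Phi$ is real analytic on all of $\HH$, so it satisfies them everywhere. \QED

\section{A construction of Calabi-Yau manifolds with minimizing geodesics}

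In this section, we prove part (d) of the Main Theorem.

\subsection{Resolutions of Ricci-flat orbifolds}\

The singularities of our quotients will not be isolated. In place of the gluing theorem used in \cite{shu}, we use the following convergence theorem.

\begin{thm}(Tosatti \cite{to}, Ruan, Zhang \cite{rz})\label{conv}
Let $V$ be a projective orbifold with a Ricci-flat K\"ahler orbifold metric $\omega_0$ in an ample class. Let $\pi:X\to V$ be a projective crepant resolution with trivial canonical bundle, and let $\kappa$ be a K\"ahler class on $X$. Let $\omega_\e$ be the Ricci-flat K\"ahler metric in the class $\pi^*[\omega_0]+\e\kappa$. As $\e\to0$:
\begin{enumerate}
\item $\omega_\e\to\pi^*\omega_0$ smoothly on compact subsets of $\pi^{-1}(V^{reg})$;
\item $(X,\omega_\e)\to(V,\omega_0)$ in the Gromov-Hausdorff sense;
\item $\pi$ is uniformly Lipschitz from $(X,\omega_\e)$ to a fixed projective embedding of $V$.
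\end{enumerate}
\end{thm}

Item (3) is the usual consequence of the uniform bound on the K\"ahler potentials and the Chern-Lu inequality. Only (1) is needed for the construction. In section 4, we will also use the next statement, where $d_\e$ and $d_0$ are the distance functions.

\begin{cor}\label{lip}
We have $d_0(\pi x,\pi x')\leq d_\e(x,x')+o(1)$, uniformly in $x,x'\in X$.
\end{cor}

\NI{\it Proof.} It suffices to argue along a subsequence of an arbitrary sequence $\e\to0$. Let $X_\infty$ be the Gromov-Hausdorff limit. By (1), the inclusions of $V^{reg}$ converge to a map which extends to a $1$-Lipschitz map $j:V\to X_\infty$. The complement of a large compact subset of $V^{reg}$ has small $\omega_\e$-volume, whereas balls of a fixed radius have volume bounded below by the Bishop-Gromov inequality. Hence $j$ is onto.

A $1$-Lipschitz surjection between isometric compact spaces is an isometry, so $j$ is an isometry by (2). By (3), the maps $\pi$ converge to a continuous map $X_\infty\to V$. This map is inverse to $j$ on $V^{reg}$, and therefore everywhere. \QED

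\subsection{The construction}\

Fix $n\geq3$, and put $d=n-1$ and $\zeta=e^{2\pi i/d}$. Let $G$ be the dihedral group of order $2d$, with generators $\rho$ of order $d$ and $\sigma$ of order $2$. We call the elements $\sigma\rho^j$ reflections. Let $G$ act on $E=\C/(\Z+i\Z)$ and on $\p_{n+1}$ by
$$\begin{array}{ll}
\rho(z)=z+1/d,\quad&\rho[x_0:x_1:x_2:\cdots]=[\zeta x_0:\zeta^{-1}x_1:x_2:\cdots],\\[2pt]
\sigma(z)=-z,&\sigma[x_0:x_1:x_2:\cdots]=[x_1:x_0:x_2:\cdots].
\end{array}$$
For general constants $a_i$, let $Y\subset\p_{n+1}$ be defined by the invariant equations
$$x_0x_1+\sum_{i=2}^{n+1}x_i^2=0,\qquad(x_0^d+x_1^d)x_2+\sum_{i=2}^{n+1}a_ix_i^n=0,$$
and let $o=[1:0:\dots:0]\in Y$.

\begin{lemma}\label{Y}
The variety $Y$ is a smooth simply connected $(n-1)$-fold with trivial canonical bundle, and $h^{p,0}(Y)=0$ for $0<p<n-1$. Furthermore:
\begin{enumerate}
\item each reflection changes the sign of the holomorphic volume form, and its fixed set in $Y$ is a nonempty smooth divisor;
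\item $\rho$ fixes $o$ and acts on $T_oY$ by the scalar $\zeta^{-1}$, and no reflection fixes $o$.
\end{enumerate}
\end{lemma}

\NI{\it Proof.} Consider the linear system on the smooth quadric which is spanned by $(x_0^d+x_1^d)x_2$ and the $x_i^n$, $i\geq2$. Its only base points are $o$ and $\sigma(o)\neq o$. In the chart $x_0=1$, the differentials of the two equations at $o$ are $dx_1$ and $dx_2$. So $Y$ is smooth at the base points, and it is smooth elsewhere by Bertini's theorem. The coordinates $x_3,\dots,x_{n+1}$ form a chart on $Y$ at $o$, which gives (2).

The degrees add up to $n+2$, so the first assertions follow from adjunction and the Lefschetz theorem. A reflection has determinant $-1$ and preserves both equations, so it changes the sign of the residue form. Its fixed set in $\p_{n+1}$ consists of a hyperplane and one point. At that point $x_0x_1\neq0$ and the other coordinates vanish, so it is not on the quadric. Hence the fixed set in $Y$ is a hyperplane section, which is smooth because it is the fixed set of an involution. \QED

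Give $E$ its flat metric and $Y$ its Ricci-flat metric in the hyperplane class. The latter is $G$-invariant by uniqueness. The product descends to a Ricci-flat metric $\omega_0$ on
$$V=(E\times Y)/G.$$
The nontrivial powers of $\rho$ act freely on $E\times Y$. Hence the fixed sets of the reflections are pairwise disjoint, and they are smooth of codimension two. Blow them up and take the quotient by $G$. This yields a projective crepant resolution $\pi:X\to V$, which replaces each transverse double point by a $(-2)$-curve.

\begin{prop}
The manifold $X$ is simply connected with trivial canonical bundle. Every Ricci-flat K\"ahler metric on $X$ has holonomy $SU(n)$.
\end{prop}

\NI{\it Proof.} The space $V$ is the quotient of $\C\times Y$ by the group of all lifts of elements of $G$. This group is generated by the lifts of reflections. Each such lift acts on $\C$ by $z\mapsto\lambda-z$ and has a fixed point in $Y$, so it has a fixed point in $\C\times Y$. By Armstrong's theorem \cite{ar}, $V$ is simply connected. Resolving the double points does not change the fundamental group.

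The holomorphic forms on $X$ are the invariant holomorphic forms on $E\times Y$. A reflection changes the sign of both $dz$ and the volume form $\Omega_Y$. So the invariant forms are spanned by $1$ and $dz\wedge\Omega_Y$. The decomposition theorem \cite{be} now shows that the holonomy is $SU(n)$. \QED

The image of $E\times\{o\}$ is a fibre of multiplicity $d$ of the elliptic fibration $V\to Y/G$. We look for geodesics near it.

\begin{thm}\label{exist}
Given $N$, for all small $\e$, the metric $\omega_\e$ of Theorem \ref{conv} has at least $N$ geometrically distinct minimizing closed geodesics. The same is true of every metric sufficiently $C^0$-close to $\omega_\e$.
\end{thm}

\NI{\it Proof.} Let $B\subset Y$ be a small closed geodesic ball about $o$. By Lemma \ref{Y}, we may assume that $B\cap\sigma(B)=\emptyset$ and that
$$\delta=\min_{b\in\partial B}d(b,\rho b)>0.$$
Then $U=(E\times B)/\langle\rho\rangle$ is a compact domain in $V^{reg}$, and we regard it as a subset of $X$. Its fundamental group is the lattice $\frac1d\Z+i\Z$. Consider the primitive classes
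$$\lambda_j=\frac1d+ij,\qquad j=1,\dots,N.$$

For the metric $\omega_0$, a straight loop in the multiple fibre represents $\lambda_j$ and has length $|\lambda_j|$. A loop in this class which meets $\partial U$ lifts to a path in $\C\times B$ from some $(z,b)$ to $(z+\lambda_j,\rho b)$, with $b\in\partial B$. Its length is at least $(|\lambda_j|^2+\delta^2)^{1/2}$.

Now take any metric sufficiently $C^0$-close to $\omega_0$ on $U$. For each $j\leq N$, there is a shortest loop in $U$ in the class $\lambda_j$, by the Arzel\`a-Ascoli theorem. The two length estimates show that it does not meet $\partial U$. Every closed curve $C^0$-close to it lies in $U$ and has the same class. It is therefore a minimizing closed geodesic of $X$. These geodesics are geometrically distinct, since the classes are primitive and $\lambda_j\neq\pm\lambda_{j'}$ for $j\neq j'$. By Theorem \ref{conv}(1), the argument applies to $\omega_\e$ for small $\e$. \QED

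\section{Holonomy and minimizing geodesics}

We now turn to the counterexamples.

\subsection{Holonomy $SU(2)$}\

\begin{thm}\label{k3}
A complete connected hyperk\"ahler four-manifold with a minimizing closed geodesic is flat. In particular, a Ricci-flat K\"ahler K3 surface has no minimizing closed geodesic.
\end{thm}

\NI{\it Proof.} In real dimension four, the flat quaternionic line of Theorem \ref{line} is a local isometry. The curvature thus vanishes on an open set, and everywhere by analyticity. A Ricci-flat K\"ahler metric on a K3 surface is hyperk\"ahler. It is not flat, because the surface is compact and simply connected. \QED

\subsection{Holonomy $Sp(m)$}\

Let $S$ be a projective K3 surface with a Ricci-flat metric $\omega_S$ in an ample class. Normalize its holomorphic two-form $\Omega_S$ to have modulus one on unitary frames. Let $V=S^m/\mathfrak S_m$, with the product metric $\omega_0$, and let $\pi:X\to V$ be the resolution by the Hilbert scheme of $m$ points.

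By Beauville \cite{be}, $X$ is simply connected, and the sum of the pullbacks of $\Omega_S$ induces a holomorphic symplectic form $\Omega$ on $X$. The metrics $\omega_\e$ of Theorem \ref{conv} have holonomy $Sp(m)$.

\begin{thm}\label{hilb}
For small $\e$, the manifold $(X,\omega_\e)$ has no flat quaternionic line, and hence no minimizing closed geodesic. The same holds for all nearby Ricci-flat K\"ahler structures.
\end{thm}

\NI{\it Proof.} Suppose that flat quaternionic lines $\Phi_\e$ exist for a sequence $\e\to0$. They are holomorphic isometric immersions $\C^2\to X$. In suitable unitary coordinates,
$$\Phi_\e^*\Omega=b_\e\,dz_1\wedge dz_2$$
for constants $b_\e>0$. These constants depend only on the length of the parallel form $\Omega$, so $b_\e\to1$ by Theorem \ref{conv}(1). After passing to a subsequence, $f_\e=\pi\circ\Phi_\e$ converges locally uniformly to a holomorphic map $f:\C^2\to V$. It is $1$-Lipschitz by Corollary \ref{lip}.

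Choose a ball $B\subset\C^2$ which $f$ maps into a single stratum of $V$. After shrinking $B$, we can write $f=\sum_im_if_i$ as a cycle, where the holomorphic maps $f_i:\bar B\to S$ have images in disjoint charts. The Lipschitz bound gives
\begin{equation}\label{one}
\sum_im_if_i^*\omega_S\leq\omega_{\C^2}.
\end{equation}
We claim that
\begin{equation}\label{two}
\sum_im_if_i^*\Omega_S=dz_1\wedge dz_2.
\end{equation}

We may assume that each chart has coordinates $(p,q)$ with $\Omega_S=dp\wedge dq$. Let $W\subset V$ be the open set of cycles with $m_i$ points in the $i$-th chart. The barycenter $(\xi_i,\eta_i)$ of these $m_i$ points is holomorphic on $W$. For the $j$-th point of a cycle, let $(p_j',q_j')$ be its displacement from the barycenter in its chart. Put
$$\varphi=\sum_{j=1}^m\big(|p_j'|^2+|q_j'|^2\big),\qquad
\Omega'=\Omega-\sum_im_i\,d\xi_i\wedge d\eta_i.$$
On $\pi^{-1}(W)$, the function $\varphi$ is continuous and plurisubharmonic, and the form $\Omega'$ is holomorphic. Off the exceptional divisor, $\Omega'=\sum_jdp_j'\wedge dq_j'$.

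Let $\Phi:B\to\pi^{-1}(W)$ be holomorphic, and write $\Phi^*\Omega'=h\,dz_1\wedge dz_2$. Then, as measures,
\begin{equation}\label{three}
|h|\leq\tfrac12(\partial_1\partial_{\bar1}+\partial_2\partial_{\bar2})(\varphi\circ\Phi).
\end{equation}
If the image of $\Phi$ is not contained in the exceptional divisor, this follows from the inequality $|\det A|\leq\frac12\operatorname{tr}A^*A$ for $2\times2$ matrices, applied off a proper analytic subset of $B$. In general, $\Phi$ is locally a uniform limit of such maps, obtained by small translations in a chart of $X$. Both sides of \eqref{three} pass to the limit.

Apply \eqref{three} to $\Phi_\e$. Since $\varphi\circ f_\e\to\varphi\circ f=0$ uniformly on $B$, the forms $\Phi_\e^*\Omega'$ tend to zero weakly. The holomorphic functions $(\xi_i,\eta_i)\circ f_\e$ converge, with their derivatives, to the coordinates of $f_i$. This proves \eqref{two}.

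Let $A_i$ be the matrix of $df_i$ in unitary frames. By \eqref{one} and \eqref{two},
$$1\leq\sum_im_i|\det A_i|\leq\frac12\sum_im_i\operatorname{tr}A_i^*A_i\leq1.$$
So each $A_i$ is a multiple of a unitary matrix, that is, $f_i^*\omega_S=h_i\,\omega_{\C^2}$. Both K\"ahler forms are closed, so $h_i$ is constant. At least one $h_i$ is positive. Then $S$ is flat on an open set, and hence everywhere, which is impossible.

Nearby Ricci-flat K\"ahler structures are again hyperk\"ahler. A flat quaternionic line is determined by one unit tangent vector, so a sequence of them for converging metrics has a convergent subsequence. Their absence is therefore an open condition. Theorem \ref{line} completes the proof. \QED

\subsection{Holonomy $SU(3)$}\

Let $T$ be the product of three copies of the elliptic curve with an automorphism of order three. Give it a flat product metric $\omega_0$. The scalar action of $\Z_3$ has a set $P$ of $27$ fixed points. Let $X$ be the crepant resolution of $T/\Z_3$. It is simply connected and has no holomorphic forms of degree one or two. Its Ricci-flat K\"ahler metrics thus have holonomy $SU(3)$. We will verify condition $(*)$ for some of them.

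Near each exceptional divisor, the model is Calabi's metric \cite{ca} on the total space of $\mathcal O_{\p_2}(-3)$. On $(\C^3\setminus0)/\Z_3$, it is $\ddb(|z|^2+\phi)$, where
$$\frac{d(|z|^2+\phi)}{d\log|z|^2}=\t:=(1+|z|^6)^{1/3},\qquad
\phi=-\tfrac16|z|^{-4}+O(|z|^{-10}).$$

\begin{lemma}\label{calabi}
A bounded complete geodesic of Calabi's metric lies in the zero section, and $H$ is positive along it.
\end{lemma}

\NI{\it Proof.} Let $s$ be the distance from the zero section. The metric has the form $ds^2+A(s)\theta^2+B(s)g_{FS}$, where $\theta$ is the connection form of the Hopf fibration. The coefficients $A$ and $B$ are positive multiples of $\tau-\tau^{-2}$ and $\tau$, where $\tau=(1+|z|^6)^{1/3}$. Both have positive derivative for $s>0$. Hence
$$\Hess(s^2)=2ds^2+s\big(A'\theta^2+B'g_{FS}\big)$$
is positive definite off the zero section. A bounded convex function on $\R$ is constant, so the geodesic lies in the zero section. This is a totally geodesic $\p_2$ with a Fubini-Study metric. \QED

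Let $r$ be the flat distance from $P$, regarded as a function on $X$, and put $r_\e=\max(r,\e)$. Let $\chi(r)$ be a fixed cutoff function which equals $1$ for small $r$. Define $\tilde\omega_\e$ to be $\omega_0$ away from $P$, and
$$\tilde\omega_\e=\ddb\big(|z|^2+\chi(r)\,\e^2\phi(z/\e)\big)$$
near each point of $P$. The next lemma is the standard estimate of the Kummer construction; compare \cite{ap,bm}.

\begin{lemma}\label{glue}
For small $\e$, there is a Ricci-flat metric $\omega_\e=\tilde\omega_\e+\ddb\psi_\e$ with
$$|\nabla^j\psi_\e|\leq C\e^6r_\e^{-1-j},\qquad j\leq6,$$
where norms and derivatives are taken with respect to $\tilde\omega_\e$.
\end{lemma}

\NI{\it Proof.} Use the scale-invariant H\"older spaces $C^{k,\alpha}_\delta$ of functions of size $r_\e^\delta$. On functions of mean zero, the Laplacian $C^{6,\alpha}_{-1}\to C^{4,\alpha}_{-3}$ has an inverse bounded independently of $\e$. Otherwise, the Schauder estimates and rescaling would produce a nonzero harmonic function of size $O(r^{-1})$ on one of three spaces. On $T\setminus P$, it would extend smoothly and have mean zero. On Calabi's space, it would tend to zero at infinity. On $\C^3\setminus0$, it would extend smoothly and tend to zero at infinity. In each case it vanishes.

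Choose $c_\e$ so that $c_\e\omega_0^3$ and $\tilde\omega_\e^3$ have equal integrals. The ratio of these volume forms is $1+O(\e^6)$, and it is constant outside a fixed region away from $P$. The nonlinear part of the equation
$$(\tilde\omega_\e+\ddb\psi)^3=c_\e\omega_0^3$$
has mean zero. On the ball of radius $C\e^6$ in $C^{6,\alpha}_{-1}$, its Lipschitz constant is $O(\e^{-3}\cdot\e^6)$. The contraction principle gives the solution. \QED

\begin{lemma}\label{green}
Let $F$ be a smooth function on $T\setminus P$ with constant Laplacian. Assume that
$$F=-\tfrac16|z-p|^{-4}+O(|z-p|^{-1})$$
near each $p\in P$. Let $(z_1,z_2,z_3)$ be any unitary coordinates on the universal cover. Then $\partial_1^2\partial_{\bar1}^2F$ does not vanish identically on any segment parallel to the real $z_1$-axis.
\end{lemma}

\NI{\it Proof.} Let $\tilde P\subset\C^3$ be the preimage of $P$. Near $p$, the function $F+\frac16|z-p|^{-4}$ has a removable singularity. Consequently
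$$-6\,\partial_1^2\partial_{\bar1}^2F=\mathrm{const}+\sum_{p\in\tilde P}\partial_1^2\partial_{\bar1}^2|z-p|^{-4}.$$
Indeed, the terms of the series are $O(|p|^{-8})$, so it converges absolutely. The difference between the left side and the series is periodic, smooth and harmonic, and thus constant.

Choose the origin so that the segment is $z=(t,0,0)$, with $t$ in a real interval. For $p=(p_1,p_2,p_3)$, put
$$t_p=\operatorname{Re}p_1,\quad k_p=|p_2|^2+|p_3|^2,\quad
d_p^2=(\operatorname{Im}p_1)^2+k_p,\quad\varrho_p=(t-t_p)^2+d_p^2.$$
Differentiation shows that the term belonging to $p$ is
$$36\,\varrho_p^{-4}-144\,k_p\,\varrho_p^{-5}+120\,k_p^2\,\varrho_p^{-6}.$$
For $t$ in a compact subset of $\C$, all but finitely many terms are holomorphic and uniformly $O(|p|^{-8})$. The series is therefore meromorphic in $t\in\C$.

Choose $p$ with $k_p>0$. The terms with a pole at $t_p+id_p$ are those of the finitely many points $p'$ with $t_{p'}=t_p$ and $d_{p'}=d_p$. The coefficient of $(t-t_p-id_p)^{-6}$ in their sum is
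$$\frac{120}{(2id_p)^6}\sum_{p'}k_{p'}^2\neq0.$$
So the meromorphic function is not constant, and it cannot be constant on an interval. \QED

\begin{thm}\label{z}
For small $\e$, the metric $\omega_\e$ of Lemma \ref{glue} satisfies $(*)$. Consequently its stable closed geodesics have bounded length, and so do those of each nearby Ricci-flat K\"ahler structure.
\end{thm}

\NI{\it Proof.} Suppose that, for a sequence $\e\to0$, there are complete geodesics $\gamma_\e$ with $H(\dot\gamma_\e)\equiv0$. Put $b_\e=\sup r_\e\circ\gamma_\e$. After passing to a subsequence, one of three cases occurs.

First, assume that $b_\e/\e$ is bounded. By Lemma \ref{glue}, the metrics $\e^{-2}\omega_\e$ converge to Calabi's metric in $C^4$ on compact sets. The geodesics converge to a bounded complete geodesic with $H\equiv0$. This contradicts Lemma \ref{calabi}.

Second, assume that $b_\e\to0$ and $b_\e/\e\to\infty$. Rescale distances by $b_\e^{-1}$, and base $\gamma_\e$ at a point where $r_\e/b_\e\to1$. The metrics converge to the flat metric on $(\C^3\setminus0)/\Z_3$. In the limit we obtain a straight segment on which $|z|$ has an interior maximum, which is impossible.

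Finally, assume that $b_\e$ is bounded below. Then arcs of the $\gamma_\e$ converge to a straight segment, which we lift to $T\setminus P$. Choose unitary coordinates in which it is parallel to the real $z_1$-axis. On $T\setminus P$, write $\omega_\e=\omega_0+\ddb v_\e$, where $v_\e=\chi\e^2\phi(z/\e)+\psi_\e$. By Lemma \ref{glue}, a subsequence of $\e^{-6}v_\e$ converges in $C^5_{loc}$ to a function $F$ with the singularities required in Lemma \ref{green}. Dividing the Monge-Amp\`ere equation by $\e^6$ shows that $F$ has constant Laplacian. On compact subsets of $T\setminus P$, the curvature satisfies
$$\e^{-6}R_{i\bar jk\bar l}(\omega_\e)\longrightarrow-\partial_i\partial_{\bar j}\partial_k\partial_{\bar l}F.$$
Hence $\partial_1^2\partial_{\bar1}^2F$ vanishes on the segment, contrary to Lemma \ref{green}.

This proves $(*)$, and the remaining assertions follow from Lemma \ref{focus}. \QED

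Theorems \ref{k3}, \ref{hilb}, \ref{z} and \ref{exist} are parts (a), (b), (c) and (d) of the Main Theorem.

\section{Remarks}

Theorem \ref{k3} holds for every Ricci-flat K\"ahler metric on a K3 surface, including the symmetric ones considered by Lye \cite{lye}. Any stable closed geodesic on such a surface can therefore be shortened by an arbitrarily small perturbation, although the second variation does not detect it. In higher dimensions, Theorem \ref{line} shows that a minimizing closed geodesic in a complete hyperk\"ahler manifold is never isolated. I do not know whether a compact manifold with holonomy $Sp(m)$ can contain a flat quaternionic line at all.

For holonomy $SU(n)$ with $n\geq3$, the results leave part of the existence question open. Theorem \ref{exist} gives minimizing geodesics on some open sets of metrics, and Theorem \ref{z} bounds their length on others. Neither decides whether every such manifold has at least one, and neither applies to the quintic. By Lemma \ref{focus}, the counting assertion of \cite{gd} could hold for a Ricci-flat quintic only if its holomorphic sectional curvature vanished identically along some complete geodesic.

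\end{document}
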